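\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbf C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K_\alpha}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\uin}{u_{\rm in}}
\newcommand{\win}{w_{\rm in}}
\newcommand{\hu}{\widehat u}
\newcommand{\hw}{\widehat w}
\newcommand{\hx}{\widehat x}
\allowdisplaybreaks

\title{Classification of separation laws for the stationary Prandtl system}
\author{Claude}
\date{Autonomous unpublished manuscript}

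\begin{document}
\maketitle

\begin{abstract}
We classify separation for the two-dimensional stationary Prandtl system with a constant adverse pressure gradient. For every Oleinik datum, monotone or not, whose solution separates at a point $x^*$, there are an integer $\ell\ge1$ and a constant $\bC>0$ such that
\[
\partial_yu(x,0)\sim\bC\,(x^*-x)^{\ell/2},\qquad u(x^*,y)-\tfrac12y^2\sim\gamma_\ell\,\bC^2y^{4\ell},
\]
with an explicit $\gamma_\ell\ne0$. The laws recently constructed by Duong, Ghoul, Iyer and Maekawa are therefore the only possible ones. When the flow does not also stagnate away from the wall, the data of order $\ell$ form a local $C^1$ manifold of codimension $\ell-1$, as these authors conjectured, and the square-root law holds on an open dense set. We also justify the second term of Goldstein's expansion of the wall shear.
\end{abstract}

\tableofcontents

\section{Introduction}
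At small viscosity, the flow past a wall is expected to consist of an Euler flow and a thin layer governed by Prandtl's equations. An adverse pressure gradient can drive the wall shear of this layer to zero, and the layer then separates. The local structure of the solution at such a point is the subject of Open Problem~5 of Oleinik and Samokhin~\cite[p.~501]{OS}. We study it for the system
\begin{equation}\label{prandtl}
\left\{\begin{aligned}
&u\partial_xu+v\partial_yu-\partial_y^2u=-1,\qquad \partial_xu+\partial_yv=0,\\
&u|_{y=0}=v|_{y=0}=0,\qquad \lim_{y\to\infty}u=\sqrt{2(x_0-x)},\qquad u|_{x=0}=\uin,
\end{aligned}\right.
\end{equation}
where $x_0>0$ is fixed. For $0<\alpha\le1$, Oleinik's class $\cK$ consists of the functions $\uin\in C_b^{2,\alpha}(\R_+)$ that are positive for $y>0$ and satisfy
\[
\uin(0)=0,\qquad \uin'(0)>0,\qquad \uin(\infty)=\sqrt{2x_0},\qquad \uin''(y)-1=O(y^2)\quad(y\downarrow0).
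\]
Each such datum generates a solution, positive for $y>0$, on a maximal interval $[0,x^*)$ with $x^*\le x_0$. Its wall shear $\lambda(x):=\partial_yu(x,0)$ is positive there. We say that the solution \emph{separates} if $\liminf_{x\uparrow x^*}\lambda(x)=0$. We call the separation \emph{pure} if, in addition, $\inf\{u(x,y):x<x^*,\ y\ge r\}>0$ for every $r>0$.

The formal theory of Goldstein~\cite{G} and Stewartson~\cite{St} predicts an expansion
\begin{equation}\label{goldstein}
\lambda(x)\sim\alpha_1t^{1/2}+\alpha_2t^{3/4}+\alpha_3t+\cdots,\qquad t=x^*-x.
\end{equation}
A linear law appears in Ruban's formal theory of marginal separation~\cite{R}. Matsui and Shirota~\cite{MaS} proved early results on the existence of a separation point. Dalibard and Masmoudi~\cite{DM} obtained $\lambda\sim\bC t^{1/2}$ for increasing $C^7$ data with $\uin''\le1$, small initial shear and a prescribed expansion at the wall. For general monotone data separating before $x_0$, Shen, Wang and Zhang~\cite{SWZ} proved $\lambda\lesssim t^{1/4}$. Recently, Duong, Ghoul, Iyer and Maekawa~\cite{DGIM} constructed, for each integer $\ell\ge1$, a prepared increasing datum with $\lambda\sim\bC t^{\ell/2}$. They proved that their solution with $\ell=1$ is stable. They conjectured that the others are stable in codimension $\ell-1$ \cite[Remark~1.3]{DGIM}, and left open whether the powers $t^{3/4},t^{5/4},\dots$ can be leading laws.

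All of these sharp laws concern specially prepared data. Our first result applies to every separating solution. With $(a)_k=a(a+1)\cdots(a+k-1)$, set
\[
\gamma_j:=\frac{(-1)^j}{2^{5j-1}(4j-1)\,(5/4)_{j-1}},\qquad\text{so that}\quad\gamma_1=-\frac1{48},\quad\gamma_2=\frac1{4480}.
\]

\begin{theorem}[Classification of separation laws]\label{thm-class}
Let $\uin\in\cK$, and assume that the solution of \eqref{prandtl} separates at $x^*$. There are an integer $\ell\ge1$, called the order of the separation, and a constant $\bC>0$ such that, for small $t=x^*-x>0$ and small $y\ge0$,
\begin{align}
\lambda(x)&=\bC\,t^{\ell/2}\bigl(1+O(t^{1/25})\bigr),\label{law}\\
u(x,y)&=\lambda(x)y+\frac{y^2}2+\bC^2\sum_{j=1}^\ell\binom\ell j\gamma_j\,t^{\ell-j}y^{4j}+O\bigl(y^2(t+y^4)^{\ell-9/20}\bigr).\label{profile}
\end{align}
In particular, $u(x^*,y)=\frac12y^2+\gamma_\ell\bC^2y^{4\ell}+O(y^{4\ell+1/5})$. If $\uin''-1$ changes sign $N$ times, then $\ell\le N+1$.
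\end{theorem}

\begin{corollary}[Monotone data]\label{cor-mono}
Every nondecreasing $\uin\in\cK$ has a pure separation at some $x^*<x_0$, so Theorem~\ref{thm-class} applies to it. If moreover $\uin''\le1$, then $\ell=1$.
\end{corollary}

We next describe the set of data of a given order. The class $\cK$ is an open subset of an affine space over
\[
\cX:=\{h\in C_b^{2,\alpha}(\R_+):h(0)=h(\infty)=0,\ h''=O(y^2)\},\qquad
\|h\|:=\|h\|_{C_b^{2,\alpha}}+\sup_{0<y\le1}\frac{|h''|}{y^2}.
\]

\begin{theorem}[Stable manifolds]\label{thm-man}
Let $\hu\in\cK$ have a pure separation of order $\ell$ at $\hx$. There are
\begin{itemize}
\item a splitting $\cX=\mathcal Z\oplus E$, with $\mathcal Z$ closed, $E\subset C_c^\infty(0,\infty)$ and $\dim E=\ell-1$,
\item a $C^1$ map $\Phi$ from a neighborhood of $0$ in $\mathcal Z$ to $E$, with $\Phi(0)=0$ and $D\Phi(0)=0$,
\end{itemize}
and a neighborhood $I$ of $\hx$, with the following property. For small $k\in\mathcal Z$ and $e\in E$, the solution with datum $\hu+k+e$ separates in $I$ with order at least $\ell$ if and only if $e=\Phi(k)$. In that case the separation is pure and of order exactly $\ell$. The point $x^*$ is a $C^1$ function of $k$, and $\bC$ is a Lipschitz function of $k$.
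\end{theorem}

\begin{theorem}[Generic square-root separation]\label{thm-gen}
The data with a pure separation of order one form an open subset of $\cK$. Its closure contains every datum with a pure separation. Moreover, every separation of order one satisfies
\begin{equation}\label{second}
\lambda(x)=\bC\,t^{1/2}+\mathfrak g\,\bC^2t^{3/4}+O(t^{4/5}),\qquad
\mathfrak g:=\frac{2^{15/4}\,\Gamma(3/4)^2}{5\sqrt\pi\,\Gamma(1/4)}\approx0.629.
\end{equation}
\end{theorem}

\paragraph{Relation to earlier results.}
Every $\ell\ge1$ occurs by \cite[Theorems~1.1 and~1.2]{DGIM}; our proofs do not use these theorems. Hence the possible exponents are exactly $\frac12,1,\frac32,\dots$. In particular, $\frac14,\frac34,\frac54,\dots$ never occur, and the bound of~\cite{SWZ} improves to the optimal $\lambda\lesssim t^{1/2}$. Formulas \eqref{law}--\eqref{profile} give
\[
\bigl|u-\bC t^{\ell/2}y-\tfrac12y^2\bigr|\lesssim t^{\ell/2+1/25}y+y^{4\ell}.
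\]
The power $y^{4\ell}$ is sharp, and replaces the $y^{2\ell+1}$ obtained in~\cite{DGIM} for the constructed solutions. Corollary~\ref{cor-mono} gives the law of~\cite{DM} under the two sign conditions of that paper alone.

The perturbation space of~\cite{DGIM} embeds continuously in $\cX$ and contains $E$, and the data constructed there are increasing. Theorem~\ref{thm-man} therefore proves the conjecture in \cite[Remark~1.3]{DGIM}. Finally, \eqref{second} justifies the second term of \eqref{goldstein}, with $\alpha_2=\mathfrak g\alpha_1^2$.

\paragraph{Ingredients.}
The Laguerre modes of the limiting linearized operator, and the use of the square root of the stream function as a weight at the wall, are taken from~\cite{DGIM}. The closest classification result known to us is that of Mizoguchi and Souplet~\cite{MiS} for the viscous Hamilton--Jacobi equation. There too, the rate is determined by intersections with a singular steady state. Our wall estimates adapt the reflection method~\cite{GNN} and the auxiliary function of Friedman and McLeod~\cite{FM}. The linear estimates use a blow-up argument of the type in~\cite{Si}. To exclude vanishing of infinite order, we apply Harnack's inequality to a Karlin--McGregor determinant~\cite{KM}.

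\begin{remark}[Scope]
As in~\cite{DM,DGIM}, the pressure gradient is constant, and we use the exact solution $u=y^2/2$. Variable pressure gradients and stagnation away from the wall are not treated. The exponents in the error terms are not optimized.
\end{remark}

\subsection*{Notation}
We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. The variable $x$ plays the role of time. By \emph{interior estimates} we mean the H\"older, $W^{2,1}_p$ and Schauder estimates for uniformly parabolic equations. They hold up to the final time, and up to the initial time for regular data. For these and for Harnack's inequality, see \cite[Chapters~IV and~VII]{L}.

\section{The linearized problem and strategy of the proof}

\subsection{Von Mises variables and ground states}
Set $\psi=\int_0^yu\,dy'$ and $w(x,\psi)=u^2$. We keep the notation $u=\sqrt w$ in these variables. Then
\begin{equation}\label{vm}
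w_x=\sqrt w\,w_{\psi\psi}-2,\qquad w(x,0)=0,\qquad w_\psi=2u_y,\qquad w_x=2(u_{yy}-1).
\end{equation}
We use the following classical facts. See \cite[Section~2.1]{OS} and \cite[Section~1.1]{DM}; they are collected in \cite[Section~4.3]{DGIM}.
\begin{itemize}
\item[(O1)] For $X<x^*$, the functions $w,w_\psi,w_x$ are bounded and continuous on $[0,X]\times[0,\infty)$. On this strip, $w\ge c_X\min\{\psi,1\}$ with $c_X>0$, $|w_x|\le C_X\psi^{3/4}$, and $w(x,\infty)=2(x_0-x)$.
\item[(O2)] The infimum of $w/\min\{\psi,1\}$ over $[0,x^*)\times(0,\infty)$ is zero.
\end{itemize}
If $x^*<x_0$, (O2) is the continuation criterion. If $x^*=x_0$, it follows from the limit at infinity. The maximum principle gives $w\le\sup\win$.

For $\lambda\ge0$, the stationary profile $\bar u=\lambda y+y^2/2$ has stream function $\bar\psi=\lambda y^2/2+y^3/6$. It defines a stationary solution $Q_\lambda$ of \eqref{vm} by $Q_\lambda(\bar\psi)=\bar u^2$. In particular,
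\[
Q_0=z^2,\qquad z:=\tfrac12(6\psi)^{2/3},
\]
and we use $z$ and $\psi$ interchangeably as coordinates. Direct computation and the arithmetic--geometric mean inequality give
\begin{equation}\label{ratios}
\frac{z(\bar\psi)^3}{\bar u^3}=\frac{y(3\lambda+y)^2}{(2\lambda+y)^3}\le1,\qquad
\frac{\psi\,\partial_\psi Q_\lambda}{Q_\lambda}=\frac43\Bigl(1-\frac{\lambda^2}{(2\lambda+y)^2}\Bigr)\in\Bigl[1,\frac43\Bigr].
\end{equation}
Thus $Q_\lambda\ge z^2$. Integrating $\partial_\psi^2Q_\lambda\le\partial_\psi^2Q_0$ then gives $Q_\lambda\le z^2+2\lambda\psi$.

For $\lambda=1$ and $\tau=1+y$, we have $2\bar u=\tau^2-1$ and $2z=(\tau^3-3\tau+2)^{2/3}=\tau^2-2+\frac43\tau^{-1}+O(\tau^{-2})$. By scaling and \eqref{ratios},
\begin{equation}\label{F}
Q_\lambda=z^2F(\lambda^2/z),\qquad F(\mu)=1+\mu-b\mu^{3/2}+O(\mu^2),\qquad 0\le\mu F'\le\tfrac12F,
\end{equation}
where $b:=2\sqrt2/3$ and $F$ is analytic in $\sqrt\mu$ near zero.

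Any solution can be compared with $Q_{\lambda(x)}$ at a fixed $x$:
\begin{equation}\label{frozen}
|w_x(x,\cdot)|\le\delta\le1\ \text{ on }[0,\psi]\quad\Longrightarrow\quad w(x,\psi)=Q_{\lambda(x)}(\psi)\,e^{O(\delta)}.
\end{equation}
Indeed, $|u_{yy}-1|\le\delta/2$ gives $u=\bar ue^{O(\delta)}$ and $\psi=\bar\psi e^{O(\delta)}$, and the second bound in \eqref{ratios} applies.

\subsection{Linearized operators}
For positive functions $w_i=u_i^2$, set
\[
L[w_1,w_2]:=\partial_x-u_1\partial_\psi^2-\frac{2+\partial_xw_2}{u_2(u_1+u_2)}.
\]
If $w_2$ solves the equation in \eqref{vm}, then
\begin{equation}\label{diff}
L[w_1,w_2](w_1-w_2)=\partial_xw_1-u_1\partial_\psi^2w_1+2.
\end{equation}
For a solution $w$, the operator $L[w,w]$ annihilates $w_x$ and $w_\psi$.

Let $L=\partial_x-\mathsf a\partial_\psi^2-\mathsf c$ have locally H\"older coefficients, with $\mathsf a>0$. We associate with it
\[
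\cL:=\frac{z^3}{\mathsf a}L=\mathsf mz^2\partial_x-2z^2\partial_z^2+z\partial_z-\mathsf k,\qquad \mathsf m=\frac z{\mathsf a},\quad\mathsf k=\frac{z^3\mathsf c}{\mathsf a}.
\]
Since $\cL z^\nu=(3\nu-2\nu^2-\mathsf k)z^\nu$,
\begin{equation}\label{barrier}
\mathsf k\le\tfrac{17}{16}\quad\Longrightarrow\quad\cL z^{3/4}\ge\tfrac1{16}z^{3/4},\qquad\cL z^{5/8}\ge\tfrac1{32}z^{5/8}.
\end{equation}
We call $L$ \emph{tame} on an $x$-interval if, uniformly on that interval, $\mathsf a$ is bounded, $\mathsf k\le17/16$ for small $z$, and $\mathsf c$ is bounded above on $\{z\ge\delta\}$ for every $\delta>0$. By (O1), $L[w,w]$ is tame on $[0,X]$ for $X<x^*$. Put
\[
g:=z^{3/4}+z^2,\qquad G:=z^{5/8}+z^3.
\]
If $L$ is tame, then $e^{Kx}g$ and $e^{Kx}G$ are strict supersolutions for large $K$, by \eqref{barrier}. Since $g/G\to0$ at zero and at infinity, the comparison principle holds in the class $O(g)$, also on subdomains. Exhaustion by bounded intervals then shows that a continuous datum $\varphi=O(g)$ generates a unique solution $Z=O(g)$ of $LZ=0$. It satisfies $|Z|\lesssim g\sup|\varphi/g|$.

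Fix a point $x_v$, the \emph{vertex}, and put $t=x_v-x$. The limiting operator $\cL_0$, with $\mathsf m=\mathsf k=1$, satisfies
\[
\cL_0(zV)=z^3\bigl(V_x-2z^{-3/2}(z^{3/2}V_z)_z\bigr).
\]
It annihilates the polynomials
\[
P_n(t,z):=z\sum_{k=0}^n\binom nk\frac{(-1)^k}{8^k(5/4)_k}\,t^{n-k}z^{2k},\qquad\text{which satisfy}\quad\partial_xP_n=-nP_{n-1}.
\]
Here $P_n/z$ is a multiple of $t^nL_n^{(1/4)}(z^2/8t)$, where $L_n^{(1/4)}$ is the Laguerre polynomial. Thus $P_n$ is homogeneous of degree $2n+1$ in $(\sqrt t,z)$, and $P_n(1,\cdot)$ has $n$ simple positive zeros.

For a fixed $0<r_0\le1/2$ and $0\le r<r_0$, define
\begin{gather*}
\rho:=\sqrt{t+z^2},\qquad\omega_\beta:=(z/\rho)^{3/4}\rho^\beta,\qquad\sigma:=1/10,\\
\Omega_r:=\{r^2\le t\le r_0^2,\ t>0,\ 0<z\le r_0\},\qquad\|Z\|_{\beta,r}:=\sup_{\Omega_r}|Z|/\omega_\beta,\qquad\|Z\|_\beta:=\|Z\|_{\beta,0}.
\end{gather*}
We call $L$ \emph{admissible} on $\Omega_r$, with constant $K$, if on this set
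\begin{equation}\label{adm}
0<\mathsf m\le2,\qquad\mathsf k\le\tfrac{17}{16},\qquad|\mathsf m-1|+|\mathsf k-1|\le K\rho^\sigma(\rho/z)^{1/4}.
\end{equation}

\begin{lemma}[Admissibility]\label{lem-adm}
Suppose that $u_i\ge z(1-C_1z^{1/2})$, $|\partial_xw_2|\le C_1z^{3/4}$ and $|w_i-z^2|\le C_2\omega_{5/2}$ on $\Omega_r$, for $i=1,2$. If $r_0$ is small in terms of $C_1$, then $L[w_1,w_2]$ is admissible on $\Omega_r$, with $K=K(C_1,C_2)$.
\end{lemma}
\begin{proof}
We have $\mathsf m=z/u_1$ and $\mathsf k=(2+\partial_xw_2)z^3/(u_1u_2(u_1+u_2))$. Both lie in $(0,1+Cz^{1/2}]$. Moreover, $|\mathsf m-1|+|\mathsf k-1|\lesssim\min\{1,A\}\le A^{1/5}$, where $A=\omega_{5/2}/z^2=\rho^{1/2}(\rho/z)^{5/4}$.
\end{proof}

\subsection{Strategy of the proof}
The theorems rest on three propositions, proved in Sections~\ref{sec-wall}--\ref{sec-sign}. The first shows that every separating solution is a perturbation of $z^2$ near the separation point.

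\begin{proposition}[A priori estimates near the wall]\label{prop-wall}
Let $\uin\in\cK$. There is $z_0>0$ such that, for $0\le x<x^*$ and $0<z\le z_0$,
\begin{gather}
u=(\lambda y+y^2/2)e^{O(y)},\qquad\psi=(\lambda y^2/2+y^3/6)e^{O(y)},\qquad y\lesssim z^{1/2},\label{wall1}\\
u\ge z(1-Cz^{1/2})\ge z/2,\qquad w\gtrsim\lambda\psi,\qquad|w_x|\lesssim z^{3/4},\label{wall2}
\end{gather}
where $\lambda=\lambda(x)$. If the solution separates, then also
\begin{equation}\label{wall3}
|w-z^2|\lesssim(x^*-x)z^{3/4}+z^{5/2}.
\end{equation}
All constants, including $z_0$, are uniform for data in a neighborhood of $\uin$.
\end{proposition}

The second expands solutions of admissible equations at the vertex. The weights $\omega_\beta$ absorb the inner layer $z\lesssim\lambda^2$, where the coefficients are far from their limits. We therefore need no advance information on the size of this layer.

\begin{proposition}[Expansion at the vertex]\label{prop-lin}
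Let $L$ be admissible on $\Omega_r$, let $n\ge0$, and suppose that $M:=\|Z\|_{3/4,r}<\infty$.
\begin{itemize}
\item[(i)] Let $r=0$, $\cL Z=0$, and $\|Z\|_\beta<\infty$ for some $\beta>2n-1$. Then there is $c\in\R$ such that $|c|+\|Z-cP_n\|_{2n+1+\sigma}\lesssim M$.
\item[(ii)] Let $0<r\le r_0/(n+2)$, $\cL Z=0$, and $Z=0$ at the points $(t,z)=(r^2,ir)$, $1\le i\le n$. Then $\|Z\|_{2n+1,r}\lesssim M$.
\item[(iii)] Let $r=0$, $2n-1<\beta'<\beta<2n+1$, and $\|Z\|_{\beta'}<\infty$. Then $\|Z\|_\beta\lesssim M+\|\cL Z\|_\beta$.
\end{itemize}
The constants depend only on $n,K,r_0$, and in \textup{(iii)} on $\beta,\beta'$.
\end{proposition}

Apply (i) successively for $n=0,1,\dots$ to a solution on $\Omega_0$ with $M<\infty$. Either $Z$ is \emph{flat}, meaning that $\|Z\|_\beta<\infty$ for all $\beta$, or it has an \emph{order} $n$:
\[
Z=cP_n+O(\omega_{2n+1+\sigma}),\qquad c\ne0.
\]
A solution of order $n$ has at least $n$ zeros in $z>0$ for each small $t$. The third proposition excludes flat solutions.

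\begin{proposition}[Sign changes bound the order]\label{prop-sign}
Let $L$ be tame on $[x_1,X]$ for every $X<x_v$. Let $Z$ be the solution of $LZ=0$ whose datum at $x_1$ is a continuous function $\varphi=O(g)$, not identically zero, with $N<\infty$ sign changes.
\begin{itemize}
\item[(i)] For $x_1<x<x_v$, the function $Z(x,\cdot)$ has at most $N$ zeros in $(0,\infty)$.
\item[(ii)] If $L$ is tame on $[x_1,x_v)$ and admissible on $\Omega_0$, then $Z$ is not flat, and its order is at most $N$.
\end{itemize}
\end{proposition}

\section{Classification and proof of Theorem~\ref{thm-class}}\label{sec-class}
Take the vertex $x_v=x^*$. The right-hand side of \eqref{wall3} is $O(\omega_{5/2})$. By Proposition~\ref{prop-wall} and Lemma~\ref{lem-adm}, the operators $L[w,z^2]$ and $L[w,w]$ are admissible on $\Omega_0$ when $r_0$ is small.

\medskip\noindent\emph{The leading mode.}
The function $Z=w-z^2$ is $O(g)$ and solves $L[w,z^2]Z=0$. This operator is tame on all of $[0,x^*)$, by \eqref{wall2} and because $\mathsf c=2/(z(u+z))\le2/z^2$.

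By (O1), there is $\delta>0$ such that, for $x\le x^*/2$, we have $Z>0$ on $0<\psi\le\delta$ and $Z<0$ on $\psi\ge1/\delta$. Angenent's theorem~\cite{A} states that a solution of a uniformly parabolic linear equation with smooth coefficients on a rectangle, which does not vanish on the lateral sides, has finitely many zeros at each time after the initial one. Hence $Z(x^*/2,\cdot)$ has finitely many sign changes. Proposition~\ref{prop-sign}(ii) gives an integer $\ell$ and $c\neq0$ with
\begin{equation}\label{expw}
w-z^2=cP_\ell+O(\omega_{2\ell+1+\sigma}).
\end{equation}
Since $\|Z\|_{5/2}<\infty$, we have $\ell\ge1$.

The function $w_x$ solves $L[w,w]w_x=0$, and $\|w_x\|_{3/4}<\infty$. It is therefore flat or has an order. By \eqref{expw}, $s^{1-2\ell}w_x(s^2t,sz)\to-\ell cP_{\ell-1}$ in distributions as $s\to0$. This identifies its order and its leading coefficient:
\begin{equation}\label{expR}
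w_x=-\ell cP_{\ell-1}+O(\omega_{2\ell-1+\sigma}).
\end{equation}

\medskip\noindent\emph{The wall shear.}
Let $z=\epsilon\sqrt t$ with $\epsilon\le1$ and $t$ small. By \eqref{expR}, \eqref{frozen} and \eqref{expw},
\begin{equation}\label{match}
w=Q_{\lambda(x)}\bigl(1+O(\epsilon^{3/4}t^{\ell-1/2})\bigr),\qquad
w=z^2+zt^\ell\bigl(c+O(\epsilon^2+\epsilon^{-1/4}t^{1/20})\bigr).
\end{equation}
Choose $\epsilon=t^{1/40}$. Then $t^\ell/z\le t^{19/40}$ and $w\asymp z^2$, so
\[
F(\lambda^2/z)-1=\frac{t^\ell}z\bigl(c+O(t^{7/160})\bigr).
\]
Since $F\ge1$ and $c\ne0$, we have $c>0$. Since $F$ is nondecreasing, \eqref{F} gives first $\lambda^2/z\to0$ and then $\lambda^2=t^\ell(c+O(t^{7/160}))$. This proves \eqref{law} with $\bC=\sqrt c$.

\medskip\noindent\emph{Reconstruction of the physical profile.}
Put $d=(t+y^4)^{1/4}$, so that $\lambda\lesssim d^2$. By \eqref{wall1},
\[
z=\tfrac12(y^3+3\lambda y^2)^{2/3}e^{O(y)}=\tfrac12y^2+O(d^3),\qquad\rho\lesssim d^2.
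\]
Thus \eqref{expR} and \eqref{vm} yield
\[
u_{yy}=1-\tfrac\ell2\,\bC^2P_{\ell-1}(t,y^2/2)+O(d^{4\ell-9/5}).
\]
Two integrations in $y$ give \eqref{profile}. By \eqref{wall2}, both $w$ and $y=\int_0^\psi w^{-1/2}$ converge uniformly near the wall as $x\uparrow x^*$, and the limit of $y$ is strictly increasing in $\psi$. Hence $u(x^*,y)$ exists for small $y$, and we may let $t\to0$ in \eqref{profile}.

Finally, $w_x(0,\cdot)=2(\uin''-1)$ is not identically zero, because $\uin$ is bounded. If it changes sign $N$ times, Proposition~\ref{prop-sign}(i) and \eqref{expR} give $\ell-1\le N$. \qed

\begin{proof}[Proof of Corollary~\ref{cor-mono}]
On each compact time interval, $w_\psi$ is a bounded solution of $L[w,w]w_\psi=0$ that is positive near the wall. Thus $w_\psi\ge0$ by comparison, and \eqref{wall2} gives $w\ge\frac14\min\{z,z_0\}^2$. The limit at infinity forces $x^*<x_0$. If $\liminf\lambda>0$, the bound $w\gtrsim\lambda\psi$ contradicts (O2). So the solution separates. By \eqref{wall1} and the boundedness of $u$, the variable $y$ is bounded away from zero exactly when $\psi$ is. The separation is therefore pure. The last assertion is the case $N=0$ of Theorem~\ref{thm-class}.
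\end{proof}

\section{Stable manifolds and proof of Theorem~\ref{thm-man}}\label{sec-man}
Let $w^h$ be the solution with datum $\hu+h$, let $x^*(h)$ be its endpoint, and put $\hw=w^0$. The vertex is now $\hx$, and $r_0$ is small, with $r_0^2<\hx/2$.

\subsection{Dependence on the datum}
Differentiating $\win(\int_0^y\uin)=\uin(y)^2$ in a direction $k$ gives, at fixed $\psi$,
\begin{equation}\label{deriv}
\delta\win=2\uin k-2\uin'\int_0^yk,\qquad\text{and hence}\qquad|\win^h-\win^{h'}|\lesssim\|h-h'\|\,\psi
\end{equation}
for small $h,h'$.

\begin{lemma}[Local dependence]\label{lem-dep}
\textup{(a)} For $X<\hx$ and $h\to0$, we have $x^*(h)>X$ and $|w^h-\hw|\le o(1)\min\{\psi,1\}$ on $[0,X]$. This holds for any reference datum, so $x^*$ is lower semicontinuous on $\cK$.

\textup{(b)} There is $\epsilon_0>0$ such that, for $\|h\|<\epsilon_0$ and $x<\min\{x^*(h),\hx+\epsilon_0\}$,
\[
w^h\gtrsim\min\{z,1\}^2,\qquad|w^h_x|\lesssim\min\{z,1\}^{3/4}.
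\]
If $x^*(h)<\hx+\epsilon_0$, then $w^h$ has a pure separation.
\end{lemma}
\begin{proof}
(a) The estimate holds at $x=0$, by \eqref{deriv} and the common limit at infinity. Let $H=\psi(1+\psi^{1/4})^{-4}\asymp\min\{\psi,1\}$. Then $H''=-\frac54\psi^{-3/4}(1+\psi^{1/4})^{-6}<0$. For $L[w^h,\hw]$ and $x\le X$ we have $|\mathsf c|H\lesssim1$ by (O1), whereas $-\mathsf aH''\gtrsim\psi^{-1/12}$ near the wall by \eqref{wall2}. Thus $e^{Kx}H$ is a supersolution, with $K$ independent of $h$. The estimate follows as long as $w^h$ exists, and (O2) then gives $x^*(h)>X$.

(b) By purity, there is $0<m\le\min\{z_0^2/4,\hx\}$ such that $\hw\ge2m$ for $z\ge z_0$. Let $X=\hx-m/8$. For small $h$, part (a) and \eqref{wall2} give $w^h\ge m$ on the parabolic boundary of $\{x\ge X,\ z\ge z_0\}$. Comparison with the solution $m-2(x-X)$ gives $w^h\ge m/2$ in this region for $x\le\hx+m/8$. The two bounds now follow from (a), \eqref{wall2} and interior estimates. The last assertion follows from (O2), as in the proof of Corollary~\ref{cor-mono}.
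\end{proof}

We treat the separation point as an additional parameter. For small $p=(h,\theta)\in\cX\times\R$, set
\[
w_p(x,\psi):=w^h(x+\theta,\psi),\qquad\hx/2\le x<\min\{\hx,\,x^*(h)-\theta\}.
\]
By Lemma~\ref{lem-dep}(b) and \eqref{wall2}, the operators $L[w^h,w^{h'}]$ and $L[w_p,w_{p'}]$ are tame with uniform constants. Apply \eqref{deriv} and comparison, then the bound on $w_x^h$ near $\hx/2$, and then comparison again. This gives
\begin{equation}\label{lip}
|w_p-w_{p'}|\lesssim\|p-p'\|\,g\qquad\text{wherever both are defined.}
\end{equation}

\subsection{The linearized flow}
Let $\cY$ be the Banach space of continuous functions on $(0,\infty)$ with finite norm $\sup|\varphi/g|$. Let $Z[\varphi]$ solve $L[\hw,\hw]Z=0$ with datum $\varphi$ at $x=0$, and set
\[
\cY_n:=\{\varphi\in\cY:\|Z[\varphi]\|_{2n+1}<\infty\}.
\]
By Proposition~\ref{prop-lin}(i), $\cY_0=\cY$, the space $\cY_{n+1}$ has codimension at most one in $\cY_n$, and $\|Z[\varphi]\|_{2n+1}\lesssim\|\varphi\|_\cY$ on $\cY_n$.

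Suppose that $\varphi_j$ is bounded in $\cY$ and converges locally uniformly to $\varphi$. Then $(\varphi_j-\varphi)/G\to0$ uniformly, so $Z[\varphi_j]\to Z[\varphi]$ pointwise. Hence each $\cY_n$ is closed under such limits, and in particular in norm.

Take $n$ nonnegative bump functions supported in disjoint intervals. A nonzero combination of them changes sign at most $n-1$ times, so it does not lie in $\cY_n$, by Proposition~\ref{prop-sign}(ii). Thus $\cY_n$ has codimension exactly $n$, and it has a complement in $C_c(0,\infty)$.

Define the bounded linear map $\cD:\cX\times\R\to\cY$ by
\[
\cD(h,\theta):=2\hu h-2\hu'\int_0^yh+\theta\,\hw_x(0,\cdot),\qquad\psi=\int_0^y\hu.
\]
For $\varphi\in C_c(0,\infty)$, the equation $\cD(h,0)=\varphi$ is solved, as in~\cite{DM}, by $h=\partial_y\bigl(\hu\int_0^y\varphi/(2\hu^2)\bigr)$. This function is continuous. It vanishes between the wall and the support of $\varphi$, and it tends to zero at infinity because $\hu'$ does. Approximating it uniformly, we obtain:
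\begin{equation}\label{dense}
\parbox{0.85\textwidth}{every $\varphi\in C_c(\psi_1,\infty)$, with $\psi_1>0$, is a limit in $\cY$ of functions $\cD(h,0)$, where $h\in C_c^\infty(0,\infty)$ vanishes for $\psi\le\psi_1$.}
\end{equation}
We may therefore choose $E\subset C_c^\infty(0,\infty)$, of dimension $\ell-1$, such that $\cD(E\times\{0\})$ is a complement of $\cY_{\ell-1}$. By \eqref{expR}, $\cD(0,1)\in\cY_{\ell-1}\setminus\cY_\ell$. Hence $\cD$ maps $E_+:=E\times\R$ isomorphically onto a complement of $\cY_\ell$. Set
\[
\mathcal T:=\cD^{-1}(\cY_\ell),\qquad\mathcal Z:=\{h\in\cX:\cD(h,0)\in\cY_{\ell-1}\}.
\]
Then $\cX=\mathcal Z\oplus E$ and $\cX\times\R=\mathcal T\oplus E_+$, and $\mathcal T$ is the graph of a bounded linear functional on $\mathcal Z$. Let $\pi$ be the projection onto $E_+$ along $\mathcal T$.

\begin{lemma}[Difference quotients]\label{lem-cone}
Let $p_j\ne p_j'$ both tend to zero, and put
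\[
e_j=\frac{p_j-p'_j}{\|p_j-p'_j\|},\qquad Z_j=\frac{w_{p_j}-w_{p'_j}}{\|p_j-p'_j\|}.
\]
Along a subsequence, $\cD e_j\to\varphi\in\cY$ and $Z_j\to Z[\varphi]$ locally uniformly. If $\|Z_j\|_{2\ell+1,r_j}$ is bounded for some $r_j\ge0$ tending to zero, then $\pi e_j\to0$.
\end{lemma}
\begin{proof}
Write $p_j=(h_j,\theta_j)$ and $p_j'=(h_j',\theta_j')$. After extraction, $e_j\to(k,\theta)$, the first component converging in $C^1_{\rm loc}[0,\infty)$. The formula for $\cD$ applies to $(k,\theta)$ and defines $\varphi\in\cY$.

The quotients $(w^{h_j}-w^{h_j'})/\|p_j-p_j'\|$ are uniformly $O(g)$. By \eqref{deriv}, their data converge locally uniformly to $\cD(k,0)$. The coefficients of their equations converge locally uniformly to those of $L[\hw,\hw]$, by Lemma~\ref{lem-dep} and interior estimates. By compactness and uniqueness, they converge to $Z[\cD(k,0)]$ locally uniformly on $[0,\hx)\times(0,\infty)$. The difference of the two shifts contributes $\theta\hw_x$ in the limit. This proves the first assertion.

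Under the additional bound, $\varphi\in\cY_\ell$. Let $f$ be a limit point of $\pi e_j$. Then $\varphi-\cD f$ is a bounded, locally uniform limit of the elements $\cD(e_j-\pi e_j)$ of $\cY_\ell$. Hence $\cD f\in\cY_\ell$, and $f=0$.
\end{proof}

\subsection{Continuation and selection of the parameters}
\begin{lemma}[Continuation]\label{lem-surv}
There are $\delta\in(0,1]$ and $\epsilon_1>0$ with the following property. Let $\|p\|<\epsilon_1$ and $0<r<r_0$, and suppose that $|w_p-\hw|\le\delta\omega_{2\ell+1}$ on the part of $\Omega_r$ where $w_p$ is defined. Then $w_p$ is defined on all of $\Omega_r$.
\end{lemma}
\begin{proof}
For $z\le\kappa\sqrt t$, the relative error in the first formula of \eqref{match} is $O(\kappa^{3/4}\min\{1,t^\ell/z\})$. On the other hand, $F(\lambda^2/z)-1\gtrsim\min\{1,t^\ell/z\}$. So $\hw>z^2$ there if $\kappa$ and $t$ are small. Using also (O1) and the second formula of \eqref{match}, we fix $\kappa,t_1,c_1>0$ such that
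\[
\hw-z^2\ge2c_1\psi\qquad\text{on }\{t=t_1,\ z\le\kappa\sqrt{t_1}\},\qquad
\hw-z^2\ge2c_1\omega_{2\ell+1}\qquad\text{on }\{t\le t_1,\ z=\kappa\sqrt t\}.
\]
Take $\delta\le c_1$. For small $p$, Lemma~\ref{lem-dep}(a) and the continuity of $\hw_\psi$ show that $w_p$ exists past $\hx-t_1$ and satisfies the first inequality with constant $c_1$.

Suppose that $w_p$ ends at some $x'\le\hx-r^2$. For small $\mu>0$, we then have $w_p\ge z^2+2\mu\psi\ge Q_\mu$ on the parabolic boundary of $\{\hx-t_1\le x<x',\ z\le\kappa\sqrt t\}$. Comparison, using $L[w_p,Q_\mu]$, gives $w_p\ge Q_\mu$ in this region. The wall shear therefore stays above $\mu$, contrary to Lemma~\ref{lem-dep}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-man}]
Let $\Sigma$ be the set of small $p=(h,\theta)$ such that $w^h$ separates at $\hx+\theta$ with order at least $\ell$. These separations are pure, by Lemma~\ref{lem-dep}(b). We write $p=q+f$ with $q\in\mathcal T$ and $f\in E_+$.

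\emph{Uniqueness.} For $p,p'\in\Sigma$, the operator $L[w_p,w_{p'}]$ is admissible on $\Omega_0$ with a uniform constant, by Proposition~\ref{prop-wall}. Also $\|w_p-w_{p'}\|_{2\ell+1}<\infty$, by \eqref{expw}. Proposition~\ref{prop-lin}(i) and \eqref{lip} give
\[
|c(p)-c(p')|+\|w_p-w_{p'}\|_{2\ell+1}\lesssim\|p-p'\|,
\]
where $c(p)$ is the coefficient of $P_\ell$ in $w_p-z^2$. Thus, near $p=0$, the order is exactly $\ell$ and $\bC=\sqrt{c(p)}$ is Lipschitz. By Lemma~\ref{lem-cone},
\begin{equation}\label{tangent}
\pi(p-p')=o(\|p-p'\|)\qquad\text{as }p,p'\to0\text{ in }\Sigma.
\end{equation}
So $\Sigma$ is, near zero, a Lipschitz graph $f=f(q)$ over a subset of $\mathcal T$.

\emph{Existence.} For small $r>0$, let $\mathcal U_r$ be the set of $p$ with $\|p\|<\epsilon_1$ such that $w_p$ is defined on $\Omega_r$ and $\|w_p-\hw\|_{2\ell+1,r}<\delta$. This set is open, by Lemma~\ref{lem-dep}(a) and \eqref{lip}. Let $\Sigma_r$ be the zero set of the continuous map
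\[
\mathcal J_r:\mathcal U_r\to\R^\ell,\qquad\mathcal J_r(p)=\bigl((w_p-\hw)|_{(t,z)=(r^2,ir)}\bigr)_{1\le i\le\ell}.
\]
For $p\in\mathcal U_r$, Lemma~\ref{lem-adm} shows that $L[w_p,\hw]$ is admissible on $\Omega_r$, uniformly in $p$ and $r$. Proposition~\ref{prop-lin}(ii) and \eqref{lip} give, after decreasing $\epsilon_1$,
\begin{equation}\label{improve}
\|w_p-\hw\|_{2\ell+1,r}\le C\|p\|\le\delta/2\qquad(p\in\Sigma_r).
\end{equation}
By \eqref{improve}, \eqref{lip} and Lemma~\ref{lem-surv}, $\Sigma_r$ is closed in the ball $\{\|p\|<\epsilon_1\}$. By \eqref{improve} and Lemma~\ref{lem-cone}, we may decrease $\epsilon_1$ again so that $\|\pi p\|\le\|p\|/3$ on $\Sigma_r$ for all small $r$. Hence $\|f\|\le\|q\|/2$ on $\Sigma_r$.

Fix $q\in\mathcal T$ with $\|q\|<\epsilon_1/2$. Consider the homotopy $(s,f)\mapsto\mathcal J_r(sq+f)$ on the relatively open subset of $[0,1]\times E_+$ where $sq+f\in\mathcal U_r$. We have just shown that its zero set is compact. Its Brouwer degree is therefore independent of $s$.

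At $s=0$, the only zero is $f=0$. By Lemma~\ref{lem-cone}, the map is differentiable there, with derivative $f\mapsto(Z[\cD f]|_{(t,z)=(r^2,ir)})_i$. This derivative is injective for small $r$. Otherwise Proposition~\ref{prop-lin}(ii), along a sequence $r\to0$, would produce a unit vector $f\in E_+$ with $\cD f\in\cY_\ell$. The degree is thus $\pm1$, and there is $f_r$ with $q+f_r\in\Sigma_r$.

Let $f$ be a limit point of $f_r$ as $r\to0$, and put $p=q+f$. By \eqref{lip}, \eqref{improve} and Lemma~\ref{lem-surv}, $w_p$ is defined on $\Omega_0$ and $\|w_p-z^2\|_{2\ell+1}<\infty$. The bound $w\gtrsim\lambda\psi$ at $z=\sqrt t$ shows that its wall shear is $O(t^{1/4})$. Hence $p\in\Sigma$, and $f(q)$ is defined for all small $q$.

\emph{Regularity.} Let $p_1=(h_1,\theta_1)=q_1+f(q_1)\in\Sigma$. Apply \eqref{tangent} with $\hu+h_1$ as the reference datum. This gives a bounded linear map $\pi_1$ of rank $\ell$ such that
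\[
\pi_1(q-q')+\pi_1\bigl(f(q)-f(q')\bigr)=o(\|q-q'\|)\qquad\text{as }q,q'\to q_1.
\]
By this relation, a linear functional that annihilates $\pi_1E_+$ also annihilates $\pi_1\mathcal T$. So $\pi_1$ maps $E_+$ isomorphically onto its range. Consequently $f$ is strictly differentiable at every $q_1$, and is therefore $C^1$. By \eqref{tangent}, $Df(0)=0$. Since $\mathcal T$ is a linear graph over $\mathcal Z$, the $E$-component of $f$ defines $\Phi$, and the $\R$-component of $q+f(q)$ is $x^*-\hx$.
\end{proof}

\section{The square-root regime and proof of Theorem~\ref{thm-gen}}
\subsection{Openness and density}
Openness is the case $\ell=1$ of Theorem~\ref{thm-man}. For density, let $\hu$ have a pure separation of order $\ell\ge2$. By induction on $\ell$, it suffices to approximate $\hu$ by data with a pure separation of lower order.

Let $h_0$ be smooth, compactly supported, and equal to $-y$ near the wall. For small $\psi_1$, we have $h_0=-y$ and $\cD(h_0,0)=y(y\hu'-2\hu)<0$ on $0<\psi\le4\psi_1$. Let $\varphi\le0$ be the product of $\cD(h_0,0)$ with a cutoff that equals one on $[0,3\psi_1]$ and vanishes beyond $4\psi_1$. Proposition~\ref{prop-sign}(ii) gives $\varphi\notin\cY_1$. The equation for $Z[\varphi]$ is uniformly parabolic near $\psi_1$ up to $\hx$, so the strong maximum principle gives $\sup_{x<\hx}Z[\varphi](x,\psi_1)<0$.

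Both properties are open in $\cY$. The function $\varphi-\cD(h_0,0)$ is bounded and vanishes for $\psi\le3\psi_1$, so it is a limit in $\cY$ of elements of $C_c(2\psi_1,\infty)$. By \eqref{dense}, both properties hold for $\cD(h,0)$, for some $h\in\cX$ equal to $-y$ where $\psi\le2\psi_1$.

Let $s>0$ be small. By \eqref{deriv}, $\win^{sh}\le\hw(0,\cdot)$ on $[0,\psi_1]$. On $\psi=\psi_1$, the quotients $(w^{sh}-\hw)/s$ are uniformly H\"older continuous, by Lemma~\ref{lem-dep}(b) and interior estimates. They converge to $Z[\cD(h,0)]$, as in the proof of Lemma~\ref{lem-cone}, and are therefore negative. Comparison gives $w^{sh}\le\hw$ for $\psi\le\psi_1$, as long as both exist. Since the wall shear of $\hw$ tends to zero, $x^*(sh)\le\hx$.

By Lemma~\ref{lem-dep}, $w^{sh}$ has a pure separation, and $x^*(sh)\to\hx$ as $s\to0$. Finally, $h\notin\mathcal Z$ because $\cY_{\ell-1}\subset\cY_1$. Since $D\Phi(0)=0$, the point $sh$ is not on the graph of $\Phi$. Its order is thus less than $\ell$.

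\subsection{The second term of the wall shear}
Let $w$ separate with order one, take $x_v=x^*$, and put $\Lambda=\bC\sqrt t$.

\medskip\noindent\emph{An approximate solution.}
We match the term $-b\Lambda^3z^{1/2}$ of $Q_\Lambda$ with
\[
S:=-8^{-1/4}b\,\bC^3\,\frac{\Gamma(-5/4)}{\Gamma(1/4)}\;z\,t^{5/4}\,U\Bigl(-\frac54,\frac54,\frac{z^2}{8t}\Bigr),
\]
where $U$ is Tricomi's function. Kummer's equation gives $\cL_0S=0$. By \cite[\S\S13.2, 13.7]{DLMF}, $U(-\frac54,\frac54,X)=X^{5/4}(1+O(X^{-1}))$ at infinity, and
\[
U\Bigl(-\frac54,\frac54,X\Bigr)=\frac{\Gamma(1/4)}{\Gamma(-5/4)}X^{-1/4}+\frac{\Gamma(-1/4)}{\Gamma(-3/2)}+O(X^{3/4})\qquad(X\to0).
\]
Both expansions may be differentiated. With $\mathfrak g$ as in \eqref{second}, it follows that
\begin{equation}\label{S}
S=-b\Lambda^3z^{1/2}+2\mathfrak g\bC^3t^{5/4}z+O(t^{1/2}z^{5/2})\qquad(z\le\sqrt t).
\end{equation}
Write $Y:=\bC^2P_1+S=Y_0+Y_1$, where $Y_0:=\Lambda^2z-b\Lambda^3z^{1/2}$. Considering $z\le\sqrt t$ and $z\ge\sqrt t$ separately, and using $\mathfrak g>0$, we find
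\[
|Y_1+\bC^2z^3/10|\lesssim z\rho^{5/2},\qquad Y_1\ge-Cz^{5/2},\qquad|Y_x|\lesssim z+\rho z^{1/2}.
\]
Set $w_a=u_a^2:=Q_\Lambda+Y_1$. Then $u_a\ge z(1-Cz^{1/2})$ and $|w_a-z^2|\lesssim z\rho^2$, so $L[w_a,w]$ is admissible. By \eqref{F}, $|Q_\Lambda-z^2-\Lambda^2z|\lesssim\Lambda^{5/2}z^{3/4}$. Together with \eqref{expw}, this gives $\|w_a-w\|_{3+\sigma}<\infty$.

\medskip\noindent\emph{The residual.}
The operator $z^3\partial_\psi^2+1$ annihilates $Y_0$. Hence $\cL_0Y=0$ reads $z^3\partial_\psi^2Y_1=z^2Y_x-Y_1$. By \eqref{diff}, the operator $\cL$ associated with $L[w_a,w]$ satisfies
\[
\cL(w_a-w)=z^2\Bigl(\frac z{u_a}\partial_xw_a-Y_x\Bigr)+\Bigl(1-\frac{2z^3}{u_a\sqrt{Q_\Lambda}\,(u_a+\sqrt{Q_\Lambda})}\Bigr)Y_1.
\]
By \eqref{F}, $|F'(\mu)-1+\frac32b\mu^{1/2}|\lesssim\mu$ for all $\mu>0$, which gives $|\partial_xw_a-Y_x|\lesssim t$. Moreover, $z/u_a$ and $z/\sqrt{Q_\Lambda}$ are $1+O(\min\{1,\rho^2/z\})$. Therefore
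\[
|\cL(w_a-w)|\lesssim z^2\rho^2+\min\{1,\rho^2/z\}\,z\rho^{5/2}\lesssim\omega_{15/4}.
\]
Proposition~\ref{prop-lin}(iii), with $n=2$, yields $|w-w_a|\lesssim z^{3/4}\rho^3$.

\medskip\noindent\emph{Matching.}
Take $z=\epsilon\sqrt t$ with $\epsilon=t^{3/16}$. The last bound, \eqref{S} and the first formula in \eqref{match} give
\[
Q_\lambda-Q_\Lambda=2\mathfrak g\bC^3t^{5/4}z+zt\,O\bigl(\epsilon^{7/4}+\epsilon^{3/2}t^{1/4}+\epsilon^{-1/4}t^{3/8}\bigr)
=z\bigl(2\mathfrak g\bC^3t^{5/4}+O(t^{85/64})\bigr).
\]
By \eqref{F}, the left-hand side equals $(\lambda^2-\Lambda^2)z(1+O(t^{5/32}))$. Thus $\lambda^2=\bC^2t+2\mathfrak g\bC^3t^{5/4}+O(t^{85/64})$, which implies \eqref{second}. \qed

\section{A priori estimates near the wall}\label{sec-wall}
We prove Proposition~\ref{prop-wall}. Fix $\psi_0,c_0>0$ such that $\win'\ge c_0$ on $[0,4\psi_0]$. This choice, and all those below, can be made uniformly for nearby data. Maximum principles are applied on $[0,X]$ with $X<x^*$, and the resulting constants do not depend on $X$.

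\medskip\noindent\emph{Monotonicity near the wall.}
For $0<a\le2\psi_0$, let $\widetilde w(x,\psi)=w(x,2a-\psi)$ on $0\le\psi\le a$. This is a solution of the equation in \eqref{vm}, and $w\le\widetilde w$ on the parabolic boundary. The zeroth-order coefficient of $L[w,\widetilde w]$ is bounded, by (O1). Hence $w\le\widetilde w$, and $w_\psi(x,a)\ge0$.

\medskip\noindent\emph{A lower bound up to $x^*$.}
On $[0,2\psi_0]$, set
\[
J=w_\psi-\eta u,\qquad\eta=\epsilon e^{-Kx}\cos\frac{\pi\psi}{4\psi_0},\qquad\mathcal Af=f_x-(uf_\psi)_\psi,
\]
where $0<\epsilon\le1$ and $\epsilon\sup u\le c_0$. By \eqref{vm}, $\mathcal Aw_\psi=0$ and $\mathcal Au=-1/u$. Since $2uu_\psi=J+\eta u$,
\[
\mathcal AJ-\tfrac32\eta_\psi J=\frac\eta u+u\eta\Bigl(K-\frac{\pi^2u}{16\psi_0^2}+\tfrac32\eta_\psi\Bigr)\ge0
\]
for large $K$. We have $J\ge0$ at $x=0$ and at $\psi=2\psi_0$. By (O1), $J>0$ near the wall, so the singular drift plays no role. Thus $J\ge0$, that is, $u_\psi\ge\eta/2$. Since $x^*\le x_0$, both $u$ and $w_\psi$ have positive lower bounds on $[0,x^*)\times[\psi_0/2,3\psi_0/2]$.

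\medskip\noindent\emph{Comparison of the two derivatives.}
Interior estimates now bound $w_x(x,\psi_0)$ on $[0,x^*)$. For large $A$, the functions $Aw_\psi\pm w_x$ are nonnegative at $\psi=\psi_0$ and on $\{0\}\times[0,\psi_0]$. They are positive near the wall, and $L[w,w]$ annihilates them. Hence they are nonnegative for $\psi\le\psi_0$. In physical variables, this reads
\begin{equation}\label{key}
|u_{yy}-1|\le Au_y\qquad(0\le x<x^*,\ \psi\le\psi_0).
\end{equation}

\medskip\noindent\emph{Integration.}
By \eqref{key}, $|u_y-\lambda-y|\le Au$. Therefore
\[
e^{-Ay}\bar u\le u\le e^{Ay}\bar u,\qquad e^{-Ay}\bar\psi\le\psi\le e^{Ay}\bar\psi.
\]
If $\psi<\min\{\psi_0,e^{-A}/6\}$, this forces $y\le1$, and then $y\lesssim\psi^{1/3}\asymp z^{1/2}$. We obtain \eqref{wall1}. Since $\bar u^2\ge2\lambda\bar\psi$, we also obtain $w\gtrsim\lambda\psi$. By \eqref{ratios},
\begin{equation}\label{zu}
\frac{z^3}{u^3}=e^{O(y)}\frac{y(3\lambda+y)^2}{(2\lambda+y)^3}\le1+Cz^{1/2},
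\end{equation}
which gives the lower bound for $u$.

As $u_y\lesssim\lambda+y$, formula \eqref{zu} also gives $u_yz^3/u^3\lesssim y$. By \eqref{key}, the operator $L[w,w]$ thus has $\mathsf k=u_{yy}z^3/u^3\le1+Cz^{1/2}$. Choose $z_0$ so small that $\mathsf k\le17/16$ and $Cz^{1/2}\le1/2$ for $z\le z_0$. Interior estimates bound $w_x$ on $z=z_0$, and compatibility gives $|w_x(0,\cdot)|\lesssim\psi$. By \eqref{barrier} and (O1), comparison with a multiple of $z^{3/4}$ completes the proof of \eqref{wall2}.

Finally, suppose that $\lambda(x_j)\to0$ with $x_j\uparrow x^*$. At a fixed $z$, the variable $y$ stays bounded below, because $u$ is bounded. Hence \eqref{zu} gives $\limsup_j|w(x_j,\cdot)-z^2|\lesssim z^{5/2}$. Integrating the bound for $w_x$ from $x$ to $x_j$ proves \eqref{wall3}. \qed

\section{Pointwise estimates for the linearized operator}\label{sec-lin}
We prove Proposition~\ref{prop-lin}, writing all functions in the variables $(t,z)$. Since $P_j(1,z)/z$ has exact degree $j$ in $z^2$, a combination of $P_0,\dots,P_{n-1}$ is determined by its values at the \emph{nodes} $(s^2,is)$, $1\le i\le n$. By homogeneity,
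\begin{equation}\label{nodes}
\max_{j<n}s^{2j+1}|c_j|\asymp\max_{1\le i\le n}\Bigl|\sum_{j<n}c_jP_j(s^2,is)\Bigr|\qquad(s>0).
\end{equation}

\begin{lemma}[Liouville property]\label{lem-liou}
Let $\beta'\le\beta<2n+1$ and $t_*\ge0$. Suppose that $\cL_0Z=0$ and $|Z|\le\omega_\beta+\omega_{\beta'}$ on $\{t>t_*,\ z>0\}$. Then $Z$ is a linear combination of $P_0,\dots,P_{n-1}$.
\end{lemma}
\begin{proof}
Let $V=Z/z$ and $\mathcal G=t^{-5/4}e^{-z^2/8t}$. The function $\mathcal G$ solves the adjoint equation $\mathcal G_t=2z^{-3/2}(z^{3/2}\mathcal G_z)_z$. Hence the moments
\[
m_j=\int_0^\infty V\,\partial_t^j\mathcal G\;z^{3/2}\,dz
\]
do not depend on $t$. Indeed, $V=O(z^{-1/4})$ at the wall, so a cutoff at $z\asymp\delta$ produces an error $O(\delta^{1/4})$. As $t\to\infty$, we have $m_j=O(t^{(\beta-1)/2-j})$. Thus $m_j=0$ for $j\ge n$.

Now $\partial_t^j\mathcal G$ is a nonzero multiple of $t^{-2j}\mathcal GP_j/z$. The Laguerre polynomials $P_j/z$ form an orthogonal basis of $L^2(\mathcal Gz^{3/2}dz)$, and this space contains $V(t,\cdot)$. Subtracting a fixed combination of $P_0,\dots,P_{n-1}$ from $Z$ therefore makes all moments vanish, and the difference is zero.
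\end{proof}

\begin{lemma}[Nonresonant estimate]\label{lem-core}
Let $2n-1<\beta'\le\beta<2n+1$, $0\le\epsilon\le1$ and $0<r\le r_0/(n+1)$. Put
\[
\varpi(s)=s^\beta+\epsilon s^{\beta'},\qquad[Z]=\sup_{\Omega_r}\frac{|Z|}{(z/\rho)^{3/4}\varpi(\rho)}.
\]
If $L$ is admissible on $\Omega_r$ and $M=\|Z\|_{3/4,r}<\infty$, then
\[
[Z]\lesssim M+[\cL Z]+\varpi(r)^{-1}\max_{1\le i\le n}|Z(r^2,ir)|.
\]
The constant depends only on $n,\beta,\beta',K,r_0$. For $n=0$, the last term is absent.
\end{lemma}
\begin{proof}
\emph{Near the wall.} Let $B=z^{3/4}t^{-3/8}\varpi(\sqrt t)$. By \eqref{barrier}, $\cL B\ge(\frac1{16}-Cz^2/t)B$. Fix $\kappa\in(0,1)$ such that $\cL B\ge B/32$ for $z\le\kappa\sqrt t$. In this region, $B$ is comparable to the weight in $[\,\cdot\,]$. We compare $\pm Z$ with a multiple of $B$ there. This is legitimate at the wall, because both functions are $o(z^{5/8})$ and $\cL z^{5/8}>0$. It follows that
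\[
[Z]\lesssim M+[\cL Z]+[Z]',
\]
where $[Z]'$ denotes the same supremum restricted to $z\ge\kappa\sqrt t$.

\emph{Compactness.} The quantity $[Z]$ is finite, since $r>0$. If the lemma fails, there are $L_j,Z_j,r_j,\epsilon_j$ with $[Z_j]=1$ for which the right-hand side of the asserted estimate tends to zero. By the first step, there are points $(t_j,z_j)$ with $z_j\ge\kappa\sqrt{t_j}$ and $|Z_j(t_j,z_j)|\gtrsim\varpi_j(\rho_j)$. Since $M_j\to0$, we have $\rho_j\to0$. We may assume that $r_j/\rho_j\to r_\infty\in[0,1]$.

The functions $Z_j(\rho_j^2t,\rho_jz)/\varpi_j(\rho_j)$ are bounded by $\omega_\beta+\omega_{\beta'}$. By \eqref{adm}, the rescaled coefficients $\mathsf m,\mathsf k$ tend to one uniformly on bounded sets away from $z=0$. The rescaled sources tend to zero there. Interior $W^{2,1}_p$ estimates give equicontinuity up to the final slices $t=(r_j/\rho_j)^2$. A subsequence therefore converges to a nonzero solution $Z_\infty$ of $\cL_0Z_\infty=0$ on $\{t>r_\infty^2\}$.

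By Lemma~\ref{lem-liou}, $Z_\infty$ is a combination of $P_0,\dots,P_{n-1}$. If $r_\infty>0$, it vanishes at the $n$ nodes $(r_\infty^2,ir_\infty)$. If $r_\infty=0$, it is $O(\rho^{\beta'})$ at the origin, with $\beta'>2n-1$. In both cases $Z_\infty=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-lin}]
For (iii), apply Lemma~\ref{lem-core} with $\epsilon>0$ and with $\beta'$ replaced by a slightly smaller exponent. The nodal term tends to zero as $r\to0$. Then let $\epsilon\to0$.

In cases (i) and (ii), we first have
\begin{equation}\label{almost}
\|Z\|_{2n+1-\sigma/2,\,r}\lesssim M.
\end{equation}
In case (ii), this is Lemma~\ref{lem-core} with $\epsilon=0$. In case (i), part (iii) shows that $\|Z\|_{2n}<\infty$, and we apply it again with $\beta'=2n$.

Let $s_0=r_0/(n+2)$. For $s\in[r,s_0]$ with $s>0$, let $P^s=\sum_{j\le n}c_j(s)P_j$ agree with $Z$ at the nodes $(s^2,is)$, $1\le i\le n+1$. By \eqref{nodes} and \eqref{almost},
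\[
\Theta(s):=\max_{j\le n}s^{2(j-n)}|c_j(s)|\lesssim Ms^{-\sigma/2}.
\]
By \eqref{adm}, $\cL P_j=(\mathsf m-1)z^2\partial_xP_j-(\mathsf k-1)P_j=O(\omega_{2j+1+\sigma})$. Since $s\le\rho$ on $\Omega_s$, it follows that
\[
\|P^s\|_{2n+1,s}+\|\cL P^s\|_{2n+1+\sigma,s}\lesssim\Theta(s).
\]
Lemma~\ref{lem-core}, with $n+1$ in place of $n$ and $\epsilon=0$, now gives
\begin{equation}\label{interp}
\|Z-P^s\|_{2n+1+\sigma,\,s}\lesssim M+\Theta(s).
\end{equation}
Evaluate \eqref{interp} at the nodes of a scale $s'\in[s,\min\{2s,s_0\}]$, and use \eqref{nodes}:
\begin{equation}\label{incr}
|c_j(s')-c_j(s)|\lesssim Ms^{2(n-j)+\sigma/2}\qquad(0\le j\le n).
\end{equation}
Summing over dyadic scales between $s$ and $s_0$ gives $|c_n(s)|\lesssim M$.

In case (ii), $P^r$ vanishes at the first $n$ nodes. So $\Theta(r)\lesssim|c_n(r)|\lesssim M$ by \eqref{nodes}, and \eqref{interp} with $s=r$ proves the claim.

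In case (i), \eqref{incr} shows that $c_n(s)$ has a limit $c$ as $s\to0$. For $j<n$, the bound on $\Theta$ gives $c_j(s)\to0$. Summing \eqref{incr} over the scales below $s$ then gives $|c_j(s)|\lesssim Ms^{2(n-j)}$. Hence $\Theta\lesssim M$, and we let $s\to0$ in \eqref{interp}.
\end{proof}

\section{Sign changes and the order of vanishing}\label{sec-sign}
We prove Proposition~\ref{prop-sign}. Split $(0,\infty)$ at zeros of $\varphi$ into consecutive intervals $I_0,\dots,I_N$, so that
\[
\varphi=\pm\sum_{i=0}^N(-1)^i\varphi_i,\qquad\varphi_i:=|\varphi|\mathbf 1_{I_i}\not\equiv0.
\]
Each $\varphi_i$ is continuous and $O(g)$. Let $Z_i$ be the solution with datum $\varphi_i$. By uniqueness, $Z=\pm\sum(-1)^iZ_i$. On the chamber $\mathcal C=\{0<\psi_0<\dots<\psi_N\}$, consider
\[
\Delta(x,\psi_0,\dots,\psi_N):=\det\bigl[Z_i(x,\psi_j)\bigr]_{0\le i,j\le N}.
\]
Each product in the expansion of the determinant, and hence $\Delta$ itself, solves
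\begin{equation}\label{det}
\partial_x\Delta=\sum_{j=0}^N\bigl(\mathsf a(x,\psi_j)\partial_{\psi_j}^2+\mathsf c(x,\psi_j)\bigr)\Delta.
\end{equation}

\medskip\noindent\emph{Positivity.}
Since the supports are ordered, $\Delta(x_1,\cdot)=\prod_j\varphi_j(\psi_j)$ on $\mathcal C$. This function is nonnegative and not identically zero. Also $\Delta=0$ when two coordinates coincide. The product $\prod_je^{Kx}G(\psi_j)$ is a strict supersolution of \eqref{det}, and the ratio of $\Delta$ to it tends to zero as $\psi_0\to0$ or $\psi_N\to\infty$. The weak and strong maximum principles give $\Delta>0$ on $(x_1,x_v)\times\mathcal C$.

Replacing the row of $Z_0$ by that of $Z$ changes at most the sign of $\Delta$. So $Z(x,\cdot)$ cannot have $N+1$ zeros, which proves (i).

\medskip\noindent\emph{A polynomial lower bound.}
Let $A_s$ be the point with $t=s^2$ and $z_j=(j+1)s$, $0\le j\le N$. Write \eqref{det} in the variables $(t/s^2,z_j/s)$, on a fixed neighborhood of the segment joining $A_{2s}$ to $A_s$, compactly contained in $\{t>0\}\times\mathcal C$. By \eqref{adm}, it is uniformly parabolic there, with bounded coefficients, uniformly for small $s$. The point $A_{2s}$ precedes $A_s$ in time. Harnack's inequality therefore gives $\Delta(A_s)\ge c\,\Delta(A_{2s})$, with $c>0$ independent of $s$. Iterating, we obtain $\Delta(A_s)\gtrsim s^m$ along a dyadic sequence $s\to0$, for some finite $m$.

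Under the hypotheses of (ii), $|Z_i|\lesssim g$ up to $x_v$. Expanding the determinant along the row of $Z$ gives
\[
s^m\lesssim\Delta(A_s)\lesssim\max_{1\le j\le N+1}\bigl|Z|_{(t,z)=(s^2,js)}\bigr|.
\]
Hence $Z$ is not flat. By (i), its order is at most $N$. \qed

\end{document}
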